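\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Optimal Exact Recovery\\ from Noisy Labels on an Arbitrary Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study exact recovery in the censored block model. Items belong to two hidden clusters, and each edge of a known graph carries a noisy label indicating whether its ends lie in the same cluster. Sharp thresholds are known for particular graphs, such as Erd\H{o}s--R\'enyi graphs, rings and grids. For general graphs, the known necessary and sufficient conditions do not match, and the known efficient algorithms need expansion or lose polylogarithmic factors.

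We determine the threshold for every graph and every fixed symmetric label noise. Let $Z$ be the Bhattacharyya coefficient of the two label distributions. Exact recovery has the same threshold as the connectivity of the graph after each edge is deleted with probability $Z$. We also give a polynomial-time algorithm that attains this threshold on every graph, with no assumption of expansion, regularity or geometry.
\end{abstract}

\section{Introduction}

In many clustering problems only some pairs of items can be compared, and the comparisons are noisy. The application decides which pairs are available. Sequencing reads link nearby sites of a genome, and pixels are compared with their neighbours. The resulting graph of comparisons may be irregular and may have bottlenecks at many scales.

The censored block model \cite{ABBS}, also called $\mathbb{Z}_2$ synchronization or planted noisy 2-XOR, is the basic model of this situation. A graph is given, its vertices are split into two hidden clusters, and each edge reports a noisy label. If the noise only erased labels, exact recovery would be possible precisely when the remaining graph is connected. No comparable criterion is known when labels can be wrong. Abbe, Bandeira, Bracher and Singer \cite{ABBS} gave bounds for deterministic graphs. Chen, Suh and Goldsmith \cite{CSG} asked which features of the noise and of the graph govern exact recovery, and answered up to constant factors for homogeneous graphs. To our knowledge, both the threshold on a general graph and the possibility of reaching it efficiently have remained open.

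We answer both questions for two clusters and fixed symmetric noise. Our starting point is the method of Yun and Proutiere \cite{YP} for the labeled stochastic block model. Their lower bound redraws the labels around one item from a distribution equidistant from two hypotheses. Their algorithm computes a rough estimate and improves it by likelihood tests. On a general graph the hardest thing to classify need not be a single item, and we apply both ideas to cuts.

\medskip\noindent{\bf Main results.}
Let $G=(V,E)$ be a graph on $n$ vertices, with parallel edges allowed. The clusters are encoded by a uniformly random $\sigma\in\{\pm1\}^V$. Given $\sigma$, each edge $uv$ independently receives a label from a finite set, with distribution $p_+$ if $\sigma_u=\sigma_v$ and $p_-$ otherwise. Throughout, we assume:
\begin{itemize}
\item[(A1)] $p_+$ and $p_-$ are distinct, have positive entries, and do not depend on $n$;
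\item[(A2)] some involution of the label set exchanges $p_+$ and $p_-$.
\end{itemize}
The standard example is that $\sigma_u\sigma_v$ is flipped with a fixed probability $\epsilon\in(0,1/2)$. An algorithm sees $G$, $p_\pm$ and the labels. It \emph{recovers the clusters exactly} if it outputs $\sigma$ or $-\sigma$. Asymptotic statements refer to an arbitrary sequence of graphs with $n\to\infty$.

The noise enters through the divergence
\[
D=\min_{y}\max\{KL(y,p_+),KL(y,p_-)\}=-\log Z,\qquad Z=\sum_{i}\sqrt{p_+(i)p_-(i)} .
\]
By (A2), the minimum is attained at $y\propto\sqrt{p_+p_-}$. For flips, $Z=2\sqrt{\epsilon(1-\epsilon)}$.

The graph enters through two quantities. Write $\partial S$ for the set of edges with exactly one end in $S$, and call it a \emph{cut} when $\emptyset\ne S\ne V$. Let $c(G)$ be the minimum size of a cut. Let $G_t$ be obtained by deleting each edge independently with probability $\ee^{-t}$. For connected $G$, define $t^\star(G)$ by
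\[
\Pb\{G_{t^\star(G)}\text{ is connected}\}=1/2 .
\]
We begin with the lower bound.

\begin{theorem}\label{thm:lower}
If some algorithm recovers the clusters exactly with high probability, then $c(G)\to\infty$ and
\[
\liminf_{n\to\infty}\frac{D}{t^\star(G)}\ge1 .
\]
Moreover, suppose that $c(G)\to\infty$ and that, for some fixed $t>D$, the graph $G_t$ is disconnected with probability bounded away from zero. Then every algorithm fails with high probability.
\end{theorem}

The Block Contraction (BC) algorithm of Section~\ref{sec:algo} matches this bound.

\begin{theorem}\label{thm:algo}
Fix $0<t<D$. If $c(G)\to\infty$ and $t^\star(G)\le t$, then the randomized BC algorithm runs in time polynomial in $|E|$ and recovers the clusters exactly with high probability.
\end{theorem}

Together, these results say that noise is equivalent to erasure at rate $Z$, both statistically and computationally.

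\begin{theorem}\label{thm:erasure}
If $G$ stays connected with high probability when each edge is deleted with some fixed probability $z>Z$, then exact recovery is possible in polynomial time. If exact recovery is possible by any algorithm, then $G$ stays connected with high probability for every fixed $z<Z$.
\end{theorem}

The exponent of the running time depends on $p_\pm$ and $t$ but not on the graph. It is large, and the algorithm is not meant to be practical. We make no claim about the critical window $D/t^\star(G)\to1$.

Section~2 compares these results with earlier work and gives examples. Sections~3 and~4 describe the proofs of Theorems~\ref{thm:lower} and~\ref{thm:algo}. The appendices contain the complete proofs.

\section{Related Work and Applications}

\subsection{Related work}

We group earlier results by the graphs they cover and the guarantee they give.

\medskip\noindent{\bf Sharp thresholds for particular graphs.}
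For Erd\H{o}s--R\'enyi graphs, the threshold was found in \cite{ABBS} for flip probability near $1/2$. Hajek, Wu and Xu \cite{HWX} attained it by semidefinite programming for fixed noise. Chen, Kamath, Suh and Tse \cite{CKST} treated randomly sampled rings, lines, grids and small-world graphs. Gaudio, Guan, Niu and Wei \cite{GGNW} treated Euclidean random graphs. These algorithms are much faster than ours, and they use the structure of the graph family. The models of \cite{YP,GGNW} also allow more clusters and asymmetric labels.

\medskip\noindent{\bf Information-theoretic bounds for general graphs.}
The necessary condition of \cite{ABBS} involves the average degree, while the sufficient condition loses a factor given by the Cheeger constant. The conditions of \cite{CSG} involve the minimum cut and a cut-homogeneity exponent, and are tight up to constants for homogeneous graphs. See also \cite{LBH}. These sufficient conditions concern the maximum likelihood estimator, which is NP-hard to compute in the worst case.

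\medskip\noindent{\bf Efficient algorithms for general graphs.}
The semidefinite program of \cite{ABBS} succeeds under a condition on the spectral gap. Approximate recovery is studied in \cite{GRSY,MMV}. Guruswami, Hsieh, Kothari and Manohar \cite{GHKM} use expander decomposition to denoise most edges of any graph whose average degree is a sufficiently large power of $\log n$. Theorem~\ref{thm:algo} needs no spectral gap and does not lose even a constant factor.

\medskip\noindent{\bf Comparisons with erasures.}
The information-percolation bounds \cite{AB,PW} control the correlation between two vertices by a connection probability. For flips, their deletion probability is $Z^2$. In the other direction, H\k{a}z\l a, Samorodnitsky and Sberlo \cite{HSS} show that a linear code of large distance that tolerates erasure rate $z$ also tolerates symmetric noise with $Z<2^z-1$. See \cite{KH} for refinements. For the code formed by the cuts of a graph, we obtain the condition $Z<z$ together with a converse. Counting small cuts to study connectivity under deletions goes back to work on network reliability \cite{Karger}.

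\subsection{Applications}

\noindent{\bf Edge connectivity alone suffices.}
While $G_t$ has $k\ge2$ components, at least $kc(G)/2$ edges of $G$ join different components. As in the proof of Lemma~\ref{lem:count}, the expected number of components is therefore at most $1+n\ee^{-c(G)t/2}$. Hence $t^\star(G)\le 2\log(2n)/c(G)$. Every graph with $c(G)\ge(2+\delta)\log(n)/D$, for a fixed $\delta>0$, thus allows exact recovery in polynomial time.

\medskip\noindent{\bf A cycle with repeated measurements.}
Repeat each edge of an $n$-cycle $\lceil a\log n\rceil$ times. The graph disconnects when two bundles of parallel edges are deleted, so $t^\star\to1/a$ and the threshold is $aD=1$. The constant $2$ above is therefore optimal. Testing each vertex with all the others known would suggest the threshold $2aD=1$, so single-vertex tests do not determine the answer.

\medskip\noindent{\bf The hypercube.}
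The connectivity threshold of the hypercube is at deletion probability $1/2$ \cite{ES}. The critical flip probability is thus $(2-\sqrt3)/4\approx0.067$. It is attained in polynomial time, although the spectral gap tends to zero.

\medskip\noindent{\bf Random sampling from a base graph.}
As in \cite{CKST}, measure each edge of a base graph $H$ a Poisson number of times with mean $\omega$. After merging parallel edges, $G_t$ has the law of $H_{\omega(1-\ee^{-t})}$. If the connectivity of $H_u$ has a sharp threshold at $u=u_n$, then exact recovery has a sharp threshold at $\omega=u_n/(1-Z)$. When $H$ is $d$-regular and $u_n=\log(n)/d$, this gives the sample size $n\log(n)/(2(1-Z))$ found for rings in \cite{CKST}.

\section{Fundamental Limits: A Change of Measure on a Random Cut}

Let $Y_e$ be the value of $\log(p_+/p_-)$ at the label of $e=uv$. By (A2),
\[
Y_e=\sigma_u\sigma_v\zeta_e,
\]
where the $\zeta_e$ are i.i.d.\ and independent of $\sigma$. They satisfy $\Ex\zeta_e>0$, $\Ex \ee^{-\zeta_e/2}=\ee^{-D}$, and $|\zeta_e|\le B$ for a constant $B$. For a set $F$ of edges, put $\zeta(F)=\sum_{e\in F}\zeta_e$. The likelihood of $y\in\{\pm1\}^V$ is proportional to $\exp(\frac12\sum_{e=uv}Y_ey_uy_v)$. Flipping $\sigma$ on a set $S$ multiplies it by $\ee^{-\zeta(\partial S)}$. Maximum likelihood is optimal under the uniform prior, so it suffices to find a cut $C$ with $\zeta(C)<0$.

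\medskip\noindent{\bf Construction of the perturbed model.}
In \cite{YP}, the labels at one item are redrawn from the distribution that attains the minimum in the divergence. We let percolation choose where to redraw. Take $t>D$ such that $G_t$ may be disconnected, and let $C$ be the boundary of one component. Redraw the labels on $C$ from a distribution slightly beyond $\sqrt{p_+p_-}/Z$, so that $\zeta(C)$ is typically negative. The cost of this change is less than $t$ per edge.

\medskip\noindent{\bf Analysis of the likelihood ratio.}
The cut $C$ contains a given edge set $F$ with probability at most $\ee^{-t|F|}$. In the second moment of the likelihood ratio, this pays for an overlap $F$ between two cuts. A tree packing argument shows that few overlaps are possible. It follows that a negative cut of size $x$ exists with probability $\ee^{-o(x)}$, and concentration raises this probability to $1-o(1)$. The second moment step resembles the proof of the spread lemma in \cite{MNSZ}. The last step is a device of Frieze \cite{Frieze}.

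\section{The Block Contraction Algorithm and its Optimality}\label{sec:algo}

We first show that if $t^\star(G)\le t$, then $G$ has at most $\ee^{(t+o(1))x}$ cuts of size $x$. When $t<D$, every cut therefore favours the truth by a margin proportional to its size. The remaining difficulty is computational. On a long cycle, an approximate global estimate is no easier to obtain than an exact one, so we cannot start from such an estimate.

The BC algorithm works in rounds. In a typical round, on a graph with $N$ vertices, it finds $\sigma_u\sigma_v$ for one edge $uv$ and contracts that edge. The edge is chosen without looking at the labels, so all the labels can be reused in every round. A round has three parts.

\medskip\noindent{\bf Part 1: Blocks.}
Vertices are grouped into blocks with $O(\log N)$ boundary edges, until no further useful grouping exists. A block may be very large, like an arc of a cycle. Its true assignment nevertheless lies in a computable list of polynomial size. Treating sets with a small boundary first is an idea from parameterized cut algorithms \cite{CCHPP}.

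\medskip\noindent{\bf Part 2: A rough local estimate.}
We find an edge and an assignment of its neighbourhood whose errors have total weight $O(\log N)$, with a constant that does not depend on the radius of the neighbourhood. If some small union of blocks expands poorly, maximum likelihood on a piece of it suffices. Otherwise the graph of blocks has few small eigenvalues, as in \cite{ABS}, and we solve a regularized semidefinite program. Grothendieck's inequality shows that the solution is accurate on average, as in \cite{MMV,GV}. The regularizer makes each local error a Lipschitz function of the data. This turns the average guarantee into one that fails with probability $O(N^{-7})$ at a chosen edge.

\medskip\noindent{\bf Part 3: Likelihood improvement.}
We try every way of correcting a bounded number of blocks near the edge, and test each correction on a polynomial family of cuts. The margin on these cuts forces every accepted correction to give the true value of $\sigma_u\sigma_v$.

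\appendix

\section{The BC Algorithm}\label{app:algo}

\noindent{\bf Constants.}
Put $s=(D-t)/5$, $K=1+6/s$ and $K_0=4K$. Choose $\eta\in(0,1]$ so small that $\eta'=3D\eta/(2s)$ satisfies $2D\eta+D\eta'\le1/2$. Put
\[
\kappa=s\eta/3,\qquad J=4K_0/\eta,\qquad f_0=(2J+5)K_0,\qquad f_1=2f_0+1 .
\]
Three further constants $\varphi$, $f_2$ and $m\ge K_0$ are fixed, in this order, in Section~\ref{sec:part2}. All constants depend only on $p_\pm$ and $t$.

\medskip\noindent{\bf Contraction.}
To contract $u$ and $v$ with a given sign, multiply $Y_e$ by that sign on the edges at $v$, identify $v$ with $u$, and discard loops. If the sign is $\sigma_u\sigma_v$, the new data have the same form as the old, with the same $\zeta_e$. Every cut of the new graph is a cut of the old one, and $t^\star$ does not increase. Within a round, $G$ denotes the current graph, $N$ its number of vertices, and $\ell=\log N$.

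\medskip\noindent{\bf Blocks.}
A vertex is \emph{weak} if it is incident to an edge of some cut with fewer than $\eta\ell$ edges. A vertex set is \emph{sound} if it contains no weak vertex. Thus
\begin{equation}\label{eq:sound}
|\partial S|\ge\eta\ell\quad\text{for every sound }S\text{ with }\emptyset\ne S\ne V.
\end{equation}
A \emph{block} is either a single vertex, or a sound set $A$ such that $|\partial A|\le K_0\ell$ and every cut of $G[A]$ has at least $\eta\ell/4$ edges.

Given a partition of $V$ into blocks, let $\Gamma$ be the multigraph on the blocks formed by the edges between different blocks. Let $W$ be its number of edges, and $d_A=|\partial A|$ the degree of $A$. For $P\subset V$, let $\vol(P)$ be the number of ends of edges of $\Gamma$ that lie in $P$. Call $P$ \emph{small} if it is sound, $\vol(P)\le m\ell$ and $|\partial P|\le m\ell$. Let $\hat\sigma_P$ be a uniformly random maximizer, over $y\in\{\pm1\}^P$, of the sum of $Y_ey_uy_v$ over the edges $e=uv$ of $G[P]$.

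\medskip\noindent{\bf Algorithm.}
While $N>\log n$, run the following round.
\begin{enumerate}
\item {\bf Parallel edges.} If two vertices are joined by more than $K\ell$ edges, contract them with the sign of the sum of $Y_e$ over these edges. End the round.
\item {\bf Blocks.} Start from the partition into single vertices. While some small $P$ has $|\partial P|\le K_0\ell$ and $\vol(P)\ge f_0\ell$, update the partition by Lemma~\ref{lem:merge} and compute $\hat\sigma_A$ for each new block $A$.
\item {\bf Few blocks.} Suppose there are at most $N^{2D\eta}$ blocks. In each block $A$, contract all pairs that no cut of $G[A]$ with fewer than $\eta'\ell$ edges separates, with the signs given by $\hat\sigma_A$. End the round.
\item {\bf Rough estimate.} If some nonempty union $T$ of sound blocks has $\vol(T)\le m\ell$ and $|\partial T|<\varphi\vol(T)$, apply Proposition~\ref{prop:nonexp}. Otherwise apply Proposition~\ref{prop:exp}. This gives an edge $uv$ and an estimate near it.
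\item {\bf Improvement.} Compute $\sigma_u\sigma_v$ by Proposition~\ref{prop:improve}, and contract $u$ and $v$.
\end{enumerate}
When $N\le\log n$, maximize the likelihood by exhaustive search and undo the contractions. As usual, we regard eigendecomposition as a polynomial-time operation.

\section{Properties of the Cuts of a Graph}

Write $E(S,S')$ for the set of edges between disjoint vertex sets $S$ and $S'$.

\begin{lemma}\label{lem:count}
Let $t^\star(G)\le t$ and $s>0$. Let $P\subset V$ and $b=|\partial P|$. Suppose that $|\partial S|\ge c>0$ for every nonempty proper subset $S$ of $P$, and put $\rho=2/c+\ee^{-sc/2}$. Then for every $x\ge0$,
\[
\#\{S\subset P:|E(S,P\setminus S)|\le x\}\le 8\,\ee^{(t+s)x}\,4^{\rho(x+b)} .
\]
\end{lemma}

\begin{proof}
Couple the graphs $G_u$, $u\ge0$, by letting each edge appear at an independent exponential time of mean one. Fix a set $S$ counted on the left. Put $F=E(S,P\setminus S)\cup\partial P$, so $|F|\le x+b$. Let $G'$ be $G[P]$ without $E(S,P\setminus S)$, and let $k_u$ be the number of components of $G'_u$. If $G_t$ is connected, then $k_t\le1+|F|$.

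When $k_u\ge2$, each component has at least $c$ boundary edges in $G$. At least $(ck_u-2|F|)/2$ edges of $G'$ then join different components. So $w_u=k_u-1-2|F|/c$ decreases by one at rate at least $cw_u/2$. This also holds when $k_u=1$, since then $w_u\le0$. Therefore $\Ex[w_{t+s}\mid G_t]\le\ee^{-sc/2}w_t$. When $G_t$ is connected, this gives $\Ex[k_{t+s}-1\mid G_t]\le\rho|F|$. By Markov's inequality,
\[
\Pb\{k_{t+s}\le k\}\ge1/4,\qquad k=1+2\rho(x+b).
\]

This event depends only on the edges of $G'$. Independently, no edge of $E(S,P\setminus S)$ has appeared by time $t+s$ with probability at least $\ee^{-(t+s)x}$. When both events occur, $G[P]_{t+s}$ has at most $k$ components and $S$ is a union of them. In any outcome, this holds for at most $2^k$ sets $S$. Summing the probabilities over $S$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:margin}
In Lemma~\ref{lem:count}, let $t=D-5s$, and let $c$ be so large that $\rho\log4\le s$. Then the count is at most $8\cdot4^{\rho b}\ee^{(D-3s)x}$. Moreover, for $x_0>0$, except with probability $O(4^{\rho b}\ee^{-2sx_0})$, every cut $C$ of $G[P]$ with $|C|\ge x_0$ satisfies $\zeta(C)>2s|C|$.
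\end{lemma}

\begin{proof}
The first claim is immediate. For $|C|=x$, Markov's inequality applied to $\ee^{-\zeta(C)/2}$ gives $\Pb\{\zeta(C)\le2sx\}\le\ee^{-(D-s)x}$. Multiply by the count and sum over $x\ge x_0$.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $h=\lfloor c(G)/2\rfloor\ge1$ and $\delta=2\log(4\ee h)/h$. For every cut $C$ of size $x$, the family
\[
\mathcal A(C)=\{C\cap C':C'\text{ is a cut of size }x\}
\]
has at most $\ee^{\delta x}$ members.
\end{lemma}

\begin{proof}
A $2h$-edge-connected graph has $h$ edge-disjoint spanning trees \cite{NW}. Each $C'$ has at most $x/h$ edges in one of them. Fix that tree and take the minimal subtree containing the ends of the edges of $C$. Cut it at these ends and at its branch vertices, which gives at most $4x$ paths.

An edge of $C$ belongs to $C'$ exactly when the tree path between its ends contains an odd number of edges of $C'$. Hence $C\cap C'$ is determined by which of the $4x$ paths meet $C'$ an odd number of times. At most $x/h$ of them do. The number of possibilities is at most $h\sum_{i\le x/h}\binom{4x}{i}\le h(4\ee h)^{x/h}\le\ee^{\delta x}$.
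\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}

If $G$ is disconnected, the success probability is at most $1/2$. Otherwise, all $\zeta_e$ on a minimum cut are negative with probability $\Pb\{\zeta_e<0\}^{c(G)}$, and $\Pb\{\zeta_e<0\}>0$ by (A1). So $c(G)\to\infty$ is necessary. The bound on $D/t^\star(G)$ follows from the last assertion of the theorem, applied along a subsequence. We prove that assertion. Assume $c(G)\to\infty$, $t>D$, and $\Pb\{G_t\text{ is disconnected}\}\ge p>0$.

\medskip\noindent{\bf The random cut.}
When $G_t$ is disconnected, let $C$ be the boundary in $G$ of the component of a fixed vertex. All edges of $C$ have been deleted. Since $\sum_x1/(2x^2)<1$, there is $x\ge c(G)$ with $\Pb\{|C|=x\}\ge p/(2x^2)$. Let $\pi$ be the law of $C$ given $|C|=x$. For every edge set $F$,
\begin{equation}\label{eq:spread}
\pi\{C\supset F\}\le(2x^2/p)\,\ee^{-t|F|}.
\end{equation}

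\medskip\noindent{\bf The perturbed model.}
Tilt the law of $\zeta_e$ by the density $\ee^{-a\zeta_e}/\Ex\ee^{-a\zeta_e}$. Let $-\mu_a$ be the tilted mean, and $D_a$ the KL divergence of the tilted law from the original one. By (A2), $\mu_{1/2}=0$ and $D_{1/2}=D$. The function $\mu_a$ is strictly increasing, so we can fix $a>1/2$ with $\mu_a>0$ and $D_a<t$. The likelihood ratio for tilting the edges of $F$ is
\[
\Lambda_F=\exp\big(D_a|F|-a(\zeta(F)+\mu_a|F|)\big).
\]

Take $\delta=o(1)$ from Lemma~\ref{lem:trace}, and note that $\delta x\ge1$. Put $\delta'=3B\sqrt\delta$. Let $\mathcal T_C$ be the event that $\big|\zeta(F)+\mu_a|F|\big|\le\delta'x$ for all $F\in\mathcal A(C)$. When $C$ is tilted, Hoeffding's inequality shows that $\mathcal T_C$ fails with probability at most $2\ee^{\delta x}\ee^{-9\delta x/2}\le1/2$. Hence, under the original law,
\[
\Xi=\sum_C\pi(C)\Lambda_C\mathbf 1_{\mathcal T_C}\qquad\text{satisfies}\qquad\Ex\,\Xi\ge1/2 .
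\]

\medskip\noindent{\bf Analysis of the likelihood ratio.}
We have $\Lambda_C\Lambda_{C'}=\Lambda_{C\cup C'}\Lambda_{C\cap C'}$ and $\Ex\Lambda_{C\cup C'}=1$. On $\mathcal T_C$, we also have $\Lambda_{C\cap C'}\le\ee^{D_a|C\cap C'|+a\delta'x}$. By \eqref{eq:spread} and Lemma~\ref{lem:trace},
\[
\Ex\,\Xi^2\le\ee^{a\delta'x}\sum_C\pi(C)\sum_{F\in\mathcal A(C)}\ee^{D_a|F|}\,\pi\{C'\supset F\}\le\frac{2x^2}{p}\,\ee^{(a\delta'+\delta)x}=\ee^{o(x)} .
\]
By Cauchy--Schwarz, $\Pb\{\Xi>0\}\ge\ee^{-o(x)}$. Let $\zeta_{\min}$ be the minimum of $\zeta(C)$ over cuts of size $x$. Since $C\in\mathcal A(C)$,
\begin{equation}\label{eq:weak}
\Pb\{\zeta_{\min}\le-(\mu_a-\delta')x\}\ge\ee^{-o(x)} .
\end{equation}

The variable $\zeta_{\min}$ is a concave $\sqrt x$-Lipschitz function of independent variables in $[-B,B]$. By Talagrand's inequality \cite[Ch.~4]{Ledoux}, it deviates from its median by $u$ or more with probability at most $4\exp(-u^2/(16B^2x))$. By \eqref{eq:weak}, the median is therefore at most $-\mu_ax/2$ for large $n$. A second application gives $\Pb\{\zeta_{\min}<0\}\to1$. On this event maximum likelihood fails, and no algorithm has a larger success probability. \qed

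\section{Performance of the BC Algorithm: Proof of Theorem~\ref{thm:algo}}

\noindent{\bf Notation and outline.}
Let $\mathcal G$ be the event that $\zeta(C)>2s|C|$ for every cut $C$ of the input graph. Lemma~\ref{lem:margin} with $P=V$ gives $\Pb(\mathcal G)\to1$. On $\mathcal G$, the same inequality holds in every contraction.

Sections~\ref{sec:prelim} to~\ref{sec:part3} analyse one round on a fixed contraction, with i.i.d.\ noise $\zeta$. Since $N>\log n$, we may assume that $N$ is large. All $O(\cdot)$ and $o(\cdot)$ bounds are uniform over the graph. After Step~1, the graph has at most $KN^2\ell$ edges. Section~\ref{sec:end} combines the rounds.

\subsection{Preliminary lemmas}\label{sec:prelim}

By Lemma~\ref{lem:margin} with $P=V$, there are $O(\ell N^{D\eta})$ weak vertices. The same lemma shows that there are polynomially many cuts with $O(\ell)$ edges. Cuts can be listed in order of size with polynomial delay \cite{VY}. Hence every search below over sets with $O(\ell)$ boundary edges takes polynomial time.

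If $P$ is sound and $|\partial P|\le m\ell$, then by \eqref{eq:sound} Lemma~\ref{lem:margin} applies with $c=\eta\ell$, and $4^{\rho b}=O(1)$.

Call $P$ \emph{regular} if every cut $C$ of $G[P]$ with $|C|>K\ell$ has $\zeta(C)>0$. The \emph{distance} between $y,y'\in\{\pm1\}^P$ is the number of edges $uv$ of $G[P]$ with $y_uy_v\ne y'_uy'_v$. If $P$ is regular, every assignment at least as likely as $\sigma_P$ is within distance $K\ell$ of $\sigma_P$.

For a block $A$, let $L(A)$ be the list of assignments within distance $K\ell$ of $\hat\sigma_A$. It has polynomial size, and it contains $\pm\sigma_A$ when $A$ is regular. Call $A$ \emph{faulty} if $\hat\sigma_A\ne\pm\sigma_A$. A single vertex is always regular and never faulty.

\begin{lemma}\label{lem:ml}
Let $P$ be sound with $|\partial P|\le m\ell$.
\begin{itemize}
\item[(i)] $P$ is regular with probability at least $1-N^{-10}$.
\item[(ii)] A block is faulty with probability at most $N^{-\kappa}$.
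\item[(iii)] If $P$ meets $O(1)$ blocks, and $P$ and these blocks are regular, then $\hat\sigma_P$ can be sampled in polynomial time from their lists.
\end{itemize}
\end{lemma}

\begin{proof}
Claims (i) and (ii) are Lemma~\ref{lem:margin} with $x_0=K\ell$ and $x_0=\eta\ell/4$. For (iii), the product of the lists, restricted to $P$, contains $\sigma_P$. Its most likely member $y$ is thus within distance $K\ell$ of $\sigma_P$. All maximizers are then within distance $2K\ell$ of $y$. We list them and choose one uniformly.
\end{proof}

We say that $P$ \emph{splits} a block if it contains some but not all of its vertices. Any set $P$ splits at most $4|\partial P|/(\eta\ell)$ blocks. By \eqref{eq:sound}, a small set contains $O(1)$ blocks. A small set therefore meets $O(1)$ blocks.

\subsection{Part 1: blocks}

\begin{lemma}\label{lem:merge}
Let $P$ be small, with $|\partial P|\le K_0\ell$ and $\vol(P)\ge f_0\ell$. In polynomial time one can find a partition into blocks with smaller $W$. It has $O(1)$ new blocks, each meeting $O(1)$ old blocks.
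\end{lemma}

\begin{proof}
The set $P$ splits at most $J$ blocks. Treat each such block $A$ in turn, using the inequality
\[
|\partial(P\setminus A)|+|\partial(A\setminus P)|\le|\partial P|+|\partial A| .
\]
If $|\partial(P\setminus A)|\le|\partial P|$, replace $P$ by $P\setminus A$. Otherwise replace $A$ by $A\setminus P$. No boundary grows, and the final set $P'$ has $\vol(P')\ge(f_0-JK_0)\ell$. Make $P'$ one part of the partition. This adds at most $K_0\ell$ edges to $\Gamma$ and removes at least $(\vol(P')-K_0\ell)/2$.

There are at most $J+1$ new parts. They are sound and have at most $K_0\ell$ boundary edges each. Repeatedly divide any such part $A=A_1\cup A_2$ along a cut with fewer than $\eta\ell/4$ edges. By \eqref{eq:sound},
\[
|\partial A_1|=|\partial A|-|\partial A_2|+2|E(A_1,A_2)|\le|\partial A|,
\]
and likewise for $A_2$. So the final pieces are blocks. If a part yields $i\ge2$ pieces, then $i\eta\ell\le K_0\ell+i\eta\ell/2$. Hence $i\le2K_0/\eta$, and dividing it adds at most $K_0\ell/2$ edges to $\Gamma$. In total, $W$ changes by at most $\frac{\ell}{2}\big((2J+4)K_0-f_0\big)<0$.
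\end{proof}

Step~2 therefore ends after $O(N^3)$ updates. The sets it considers do not depend on the labels. By Lemma~\ref{lem:ml}, all its blocks are regular, and their estimates are computed correctly, except with probability $O(N^{-7})$.

\begin{lemma}\label{lem:few}
If Step~3 applies, it leaves at most $N/2$ vertices. All its signs are correct except with probability $O(N^{-D\eta})$.
\end{lemma}

\begin{proof}
In a Gomory--Hu tree of $G[A]$ \cite{GH}, each tree edge represents a distinct cut. The minimum cut between two vertices is the smallest of these cuts along their tree path. Delete the tree edges whose cuts have fewer than $\eta'\ell$ edges. The remaining components are the classes contracted in Step~3. By Lemma~\ref{lem:margin} there are $O(N^{D\eta'})$ classes per block, and so $O(\sqrt N)$ in total.

By the same lemma, $\hat\sigma_A$ is at distance less than $\eta'\ell$ from $\sigma_A$, except with probability $O(N^{-2s\eta'})=O(N^{-3D\eta})$. In that case $\hat\sigma_A\sigma_A$ is constant on each class. Sum over the at most $N^{2D\eta}$ blocks.
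\end{proof}

\subsection{Part 2: a rough local estimate}\label{sec:part2}

From now on there are more than $N^{2D\eta}$ blocks. Since $\Gamma$ is connected, $W\ge N^{2D\eta}-1$. The number of weak vertices is thus $o(W/\ell)$. By \eqref{eq:sound}, the number of blocks is at most $3W/(\eta\ell)$. Denote the two end blocks of an edge $e$ of $\Gamma$ by $e^-$ and $e^+$. For a function $g$ on the blocks, put
\[
\cE(g)=\sum_{e\in\Gamma}(g(e^+)-g(e^-))^2,\qquad\|g\|^2=\sum_Ad_Ag(A)^2 .
\]

\noindent{\bf Local weights.}
Fix a constant $f\ge K_0$, called the \emph{tolerance}. Put
\[
q=\lfloor f/\eta\rfloor,\qquad\beta=\frac{s\eta}{8Bq^2}.
\]
Note that $\beta<1$, since $D\le B/2$. A block is \emph{heavy} if $d_A>2f\ell$, in which case it is a single vertex. A block that is not heavy is \emph{light} if it is sound, and \emph{poor} otherwise. Two light blocks are \emph{linked} if at least $\beta\ell$ edges join them.

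For an edge $e$ of $\Gamma$, let $\cK_j$ be the set of light blocks reached from a light end of $e$ by at most $j$ links. The \emph{core} of $e$ is $\cK=\cK_{2q+1}$. We identify a set of blocks with its union. Define
\[
\nu_e(A)=\begin{cases}\min\{d_A,\,2f\ell\}&\text{if }A\in\cK\cup\{e^-,e^+\},\\[2pt]
\min\{d_A,\,(f/\beta)\,|E(A,\cK)|\}&\text{otherwise.}\end{cases}
\]

The edge $e$ is \emph{usable} if neither end is poor and the poor blocks have total weight at most $\beta\ell$. A \emph{rough estimate} at $e$ is an assignment $y^0$ of the vertices in the blocks of positive weight with the following property. After possibly replacing $\sigma$ by $-\sigma$, the blocks $A$ with $y^0_A\ne\sigma_A$ have total weight at most $f\ell$.

\begin{lemma}\label{lem:local}
Each $\nu_e$ is supported on $O(\ell)$ blocks. There is a constant $C_1=C_1(f)\ge1$ such that each $\nu_e$ has total mass at most $C_1\ell$ and, for all $A$ and $g$,
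\begin{align}
\sum_e\nu_e(A)&\le C_1\ell\,d_A,\label{eq:loc1}\\
\sum_e\sum_A\nu_e(A)\,(g(A)-g(e^-))^2&\le C_1\ell\,\cE(g).\label{eq:loc2}
\end{align}
The constant $C_1$ does not depend on $\varphi$ or $m$ except through $f$.
\end{lemma}

\begin{proof}
A light block has at most $2f/\beta$ links. So a core has $O(1)$ blocks and $O(\ell)$ incident edges in $\Gamma$. This bounds the support and the mass. Also, a given block lies in the core of only $O(\ell)$ edges $e$. Hence a given edge is incident to the core of only $O(\ell)$ edges $e$.

For \eqref{eq:loc1}, the $d_A$ edges at $A$ contribute at most $2f\ell$ each. The edges whose core contains $A$ contribute at most $d_A$ each. The others contribute $O(\ell)$ in total for each edge at $A$.

For \eqref{eq:loc2}, let $\cE_e$ be the part of $\cE(g)$ coming from edges incident to the core of $e$. Put $H_e=\cE_e+\ell(g(e^+)-g(e^-))^2$. A link $AA'$ in the core gives $\ell(g(A)-g(A'))^2\le\cE_e/\beta$. Thus $\ell(g(A)-g(e^-))^2=O(H_e)$ for $A\in\cK\cup\{e^-,e^+\}$. For any other block $A$, charge its weight to its edges $AA'$ into the core, at most $f/\beta$ to each, and use
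\[
(g(A)-g(e^-))^2\le2(g(A)-g(A'))^2+2(g(A')-g(e^-))^2 .
\]
The inner sum in \eqref{eq:loc2} is therefore $O(H_e)$. Finally, $\sum_eH_e=O(\ell\,\cE(g))$.
\end{proof}

We can now fix $\varphi$. With $\beta$ and $C_1$ taken at tolerance $f_1$, put
\[
\varphi=\min\Big\{\frac{\eta}{f_0},\ \frac{\beta}{8C_1(J+1)}\Big\}.
\]

\begin{proposition}\label{prop:nonexp}
Suppose some nonempty union $T$ of sound blocks has $\vol(T)\le m\ell$ and $|\partial T|<\varphi\vol(T)$. In polynomial time one can find a usable edge and a rough estimate at it, for tolerance $f_1$, except with probability $O(N^{-7})$.
\end{proposition}

\begin{proposition}\label{prop:exp}
If there is no such $T$, the same conclusion holds for tolerance $f_2$.
\end{proposition}

\subsubsection{Proof of Proposition~\ref{prop:nonexp}}

Since $2W>m\ell$, we have $T\ne V$. By \eqref{eq:sound}, $\vol(T)\ge\eta\ell/\varphi\ge f_0\ell$. Starting from $T$, repeatedly divide a piece along a cut with at most $K\ell$ edges whose two sides both have volume at least $f_0\ell$. There are at most $m/f_0$ pieces. Their boundaries sum to at most $(\varphi+2K/f_0)m\ell\le m\ell$, so all pieces are small.

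Step~2 has ended, so each final piece $P$ has $|\partial P|>4K\ell$. Each division adds at most $2K\ell$ to the sum of the boundaries. Hence $\sum_P|\partial P|\le|\partial T|+\frac12\sum_P|\partial P|$, and some final piece satisfies
\[
|\partial P|\le2\varphi\vol(P).
\]

Let $P^\circ$ be the union of the blocks contained in this piece $P$. The blocks split by $P$ have total degree at most $J|\partial P|$. So $\vol(P^\circ)\ge\vol(P)-J|\partial P|$ and $|\partial P^\circ|\le(J+1)|\partial P|$. The number of edges of $\Gamma$ inside $P^\circ$ is therefore at least
\[
\tfrac12\big(\vol(P)-(2J+1)|\partial P|\big)\ge\vol(P)/4 .
\]
Apply \eqref{eq:loc2} to the indicator of $P^\circ$. For one of these edges $e$, the blocks outside $P^\circ$ have weight at most $8C_1(J+1)\varphi\ell\le\beta\ell$. This edge is usable, because $P$ is sound.

Let $y^0$ equal $\hat\sigma_P$ on $P$, and let it be arbitrary elsewhere. By Lemma~\ref{lem:ml}, we may assume that $P$ is regular and that $\hat\sigma_P$ has been computed. The set $S=\{v\in P:\hat\sigma_P(v)\ne\sigma_v\}$ then has $|E(S,P\setminus S)|\le K\ell$. Since $P$ cannot be divided further, $\vol(S)<f_0\ell$ after possibly replacing $\sigma$ by $-\sigma$.

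The blocks contained in $S$ have weight less than $f_0\ell$. At most $4K/\eta$ blocks of $P^\circ$ are split by $S$, and they have weight at most $f_0\ell$. The blocks outside $P^\circ$ have weight at most $\ell$. The total is at most $f_1\ell$. \qed

\subsubsection{Proof of Proposition~\ref{prop:exp}}

\noindent{\bf Constants.}
Put $\lambda=\varphi^2/4$. Choose $\theta\in(0,1/2]$ with $K_0\log\frac{1+\theta}{1-\theta}\le\kappa$. Let $C_2$ be the absolute constant in \eqref{eq:conc} below. Put
\[
\mu=\Big(\frac\theta3\Big)^3\frac{\Ex\zeta_e}{B},\qquad C_3=\frac{12C_2}{\mu\sqrt\lambda},\qquad f_2=16C_3^2+1+K_0\lceil11/\kappa\rceil .
\]
In this proof the weights are taken at tolerance $f_2$, and $C_1=C_1(f_2)$. The last constant is $m=\max\{K_0,(80C_1/\eta)^2\}$.

\medskip\noindent{\bf There are few small eigenvalues.}
Let $\Delta$ be the self-adjoint operator with quadratic form $\cE$ for the norm $\|\cdot\|$. We claim that the number $k$ of its eigenvalues below $\lambda$ satisfies
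\begin{equation}\label{eq:rank}
k\le\frac{8W}{\eta\sqrt m\,\ell}\le\frac{W}{10C_1\ell}.
\end{equation}

First let $g\ge0$ be supported on sound blocks of total degree at most $m\ell$. Apply the hypothesis to the level sets of $g^2$, and then Cauchy--Schwarz:
\[
\varphi\|g\|^2\le\sum_e|g(e^+)^2-g(e^-)^2|\le\sqrt{2\cE(g)}\,\|g\| .
\]
Next let $g\ge0$ vanish on the weak vertices and satisfy $\sum_Ad_Ag(A)\le1$. Put $a=1/(m\ell)$. The previous bound applies to $(g-a)_+$, and $(g-a)_+^2\ge g^2-2ag$. Hence
\[
\cE(g)\ge\cE((g-a)_+)\ge\tfrac12\varphi^2(\|g\|^2-2a).
\]

Let $\Delta_0$ be the principal submatrix of $\Delta$ on the sound blocks. For a sound block $A$, the function $g_u=\ee^{-u\Delta_0}(\mathbf 1_A/d_A)$ is nonnegative and has $\sum_{A'}d_{A'}g_u(A')\le1$. Since $\frac{d}{du}\|g_u\|^2=-2\cE(g_u)$, we obtain $\|g_u\|^2\le\ee^{-\varphi^2u}/d_A+2a$. Choose $u$ with $\ee^{-\varphi^2u}=1/m$, multiply by $d_A$, and sum over $A$:
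\[
\Tr\ee^{-2u\Delta_0}\le\frac{3W}{\eta m\ell}+\frac{4W}{m\ell}\le\frac{7W}{\eta m\ell}.
\]
Each eigenvalue of $\Delta_0$ below $\lambda$ contributes at least $m^{-1/2}$ to this trace. By interlacing, restoring the weak vertices adds $o(W/\ell)$ such eigenvalues. This proves \eqref{eq:rank}.

\medskip\noindent{\bf Selecting many edges.}
For a measure $\nu$ on the blocks, put $Q_\nu(g)=\min_{z\in\mathbb R}\sum_A\nu(A)(g(A)-z)^2$. Let $M=\lfloor W/(10C_1^2\ell)\rfloor$. We construct usable edges $e_1,\dots,e_M$ and measures $\nu_i\le\nu_{e_i}$, each missing mass at most $\ell$, such that
\begin{equation}\label{eq:select}
\sum_{i=1}^MQ_{\nu_i}(g)\le\frac4\lambda\,\cE(g)\qquad\text{for all }g .
\end{equation}

We use the barrier method of \cite{BSS}, in the form for matrices of any rank \cite{CHS}. For a symmetric $\mathbf S\prec uI$, put $\Phi_u(\mathbf S)=\Tr(uI-\mathbf S)^{-1}$. Let $u'>u$, $\mathbf R=(u'I-\mathbf S)^{-1}$ and $\mathbf A\succeq0$. If
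\begin{equation}\label{eq:barrier}
\frac{\Tr(\mathbf A\mathbf R^2)}{\Phi_u(\mathbf S)-\Phi_{u'}(\mathbf S)}+\Tr(\mathbf A\mathbf R)\le1,
\end{equation}
then $\mathbf S+\mathbf A\prec u'I$ and $\Phi_{u'}(\mathbf S+\mathbf A)\le\Phi_u(\mathbf S)$. This follows from $(I-\mathbf T)^{-1}\preceq I+\mathbf T/(1-\Tr\mathbf T)$ with $\mathbf T=\mathbf R^{1/2}\mathbf A\mathbf R^{1/2}$. Note also that $\Phi_u(\mathbf S)-\Phi_{u'}(\mathbf S)\ge(u'-u)\Tr\mathbf R^2$.

Let $\mathcal U$ be the span of the eigenfunctions of $\Delta$ with eigenvalues in $(0,\lambda)$, with inner product given by $\cE$. Let $\mathbf A_e$ represent $Q_{\nu_e}$ on $\mathcal U$. By \eqref{eq:loc2}, the average of $\mathbf A_e$ over the $W$ edges is at most $(C_1\ell/W)I$. Start with $\mathbf S=0$ and $u=1$, so that $\Phi_u(\mathbf S)\le k$. At each step take $u'=u+1/M$. We exclude three kinds of edges.
\begin{itemize}
\item Edges for which $\mathbf A_e$ violates \eqref{eq:barrier}. The left side has average at most $(C_1\ell/W)(M+k)\le1/5$, so these form a fraction at most $1/5$. If $\mathcal U=\{0\}$, this condition is omitted.
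\item Edges with $\nu_e(\mathcal D)>\ell$, where $\mathcal D$ is the set of blocks $A$ to which the earlier $\nu_i$ give total mass more than $d_A$. The total degree of $\mathcal D$ is at most $MC_1\ell$. By \eqref{eq:loc1}, these edges form a fraction at most $1/10$.
\item Edges that are not usable. The poor blocks have total degree $o(W)$. By \eqref{eq:loc1}, these edges form a fraction $o(1)$.
\end{itemize}
Choose any remaining edge as $e_i$. Add $\mathbf A_{e_i}$ to $\mathbf S$, replace $u$ by $u'$, and let $\nu_i$ be $\nu_{e_i}$ with $\mathcal D$ removed.

At the end, $\mathbf S\prec2I$ and $\sum_i\nu_i(A)\le2d_A$. Write $g$ as a constant plus $g_1+g_2$, where $g_1\in\mathcal U$ and $g_2$ lies in the eigenspaces with eigenvalues at least $\lambda$. Then
\[
\sum_iQ_{\nu_i}(g)\le2\sum_iQ_{\nu_i}(g_1)+2\sum_iQ_{\nu_i}(g_2)\le4\cE(g_1)+4\|g_2\|^2\le\frac4\lambda\cE(g),
\]
which is \eqref{eq:select}.

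\medskip\noindent{\bf The semidefinite program.}
For each edge $e=uv$ of $\Gamma$, with $u\in A$ and $v\in A'$, draw a random sign $\hat Y_e$ with mean $Y_e/B$. Draw also $\xi_e,\xi_{e,A},\xi_{e,A'}$ independently with density $(1+\theta x)/2$ on $[-1,1]$. Put
\[
U_e=\hat Y_e\,\hat\sigma_A(u)\,\hat\sigma_{A'}(v)\,\xi_e\,\xi_{e,A}\,\xi_{e,A'} .
\]
The added noise will give concentration in spite of the faulty blocks.

Let $\mathcal X$ be the set of positive semidefinite matrices indexed by the blocks, with unit diagonal. Write $X_e=X_{e^-e^+}$. Let $\omega_i(A,A')$ be $\nu_i(A)\nu_i(A')$ divided by the total mass of $\nu_i$, and zero if $\nu_i=0$. Put $\|X\|_i^2=\sum_{A,A'}\omega_i(A,A')X_{AA'}^2$. The algorithm maximizes over $\mathcal X$ the concave function
\begin{equation}\label{eq:sdp}
\sum_eU_eX_e-\frac\mu8\,\Omega(X),\qquad\Omega(X)=\sum_eX_e^2+\frac\lambda8\sum_{i=1}^M\|X\|_i^2 .
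\end{equation}

For the analysis, write $\hat\sigma_A\sigma_A=\tau_A\varepsilon_A$, where $\tau_A$ is a sign and $\varepsilon_A\in\{\pm1\}^A$ equals $1$ at a fixed vertex of $A$. The vector $\varepsilon_A$ is determined by the noise inside $A$ and the tie-breaking. So the $\varepsilon_A$ are independent of each other and of the noise on $\Gamma$. Also $\varepsilon_A\equiv1$ unless $A$ is faulty. The signs $\chi_e=\hat Y_e\sigma_u\sigma_v$ are i.i.d.\ with mean $\Ex\zeta_e/B$. Then $U_e=\tau_A\tau_{A'}\bar U_e$, where
\begin{equation}\label{eq:gauge}
\bar U_e=(\chi_e\xi_e)\,(\varepsilon_A(u)\xi_{e,A})\,(\varepsilon_{A'}(v)\xi_{e,A'}).
\end{equation}
The law of $\bar U$ does not depend on $\sigma$. If $X$ is a maximizer for $U$, then $\bar X_{AA'}=\tau_A\tau_{A'}X_{AA'}$ is a maximizer for $\bar U$. The local errors are
\[
R_i=\|X-\tau\tau^\top\|_i=\|\bar X-\mathbf 1\mathbf 1^\top\|_i .
\]

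\medskip\noindent{\bf The errors are small on average.}
Put $\Theta=\sum_e(1-\bar X_e)$. Write $\bar X$ as a Gram matrix of unit vectors and apply \eqref{eq:select} to each coordinate. This gives
\begin{equation}\label{eq:gram}
\sum_i\sum_{A,A'}\omega_i(A,A')(1-\bar X_{AA'})\le\frac8\lambda\,\Theta .
\end{equation}
Compare $\bar X$ with the feasible matrix $\mathbf 1\mathbf 1^\top$ in \eqref{eq:sdp}. Using $1-x^2\le2(1-x)$ and \eqref{eq:gram}, we get $\sum_e\bar U_e(1-\bar X_e)\le\mu\Theta/2$. Equivalently,
\[
\frac\mu2\,\Theta\le\sum_e(\mu-\bar U_e)(1-\bar X_e).
\]

Let $U^0_e$ be \eqref{eq:gauge} with every $\varepsilon_A$ replaced by $1$. These variables are independent, lie in $[-1,1]$, and have mean $\mu$. The right side above is at most
\[
4\,\#\{\text{edges of }\Gamma\text{ at faulty blocks}\}+2\sup_{X'\in\mathcal X}\Big|\sum_e(U^0_e-\mu)X'_e\Big| .
\]
The first term has expectation $O(WN^{-\kappa})$. By Grothendieck's inequality, the supremum is at most twice the maximum of $\sum_e(U_e^0-\mu)x(e^-)x'(e^+)$ over sign vectors $x,x'$. There are $\ee^{O(W/\ell)}$ such pairs. By Hoeffding's inequality, the maximum has expectation $O(W/\sqrt\ell)$.

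Thus $\Ex\Theta=o(W)$. Since $(1-x)^2\le2(1-x)$ on $[-1,1]$, \eqref{eq:gram} gives $\sum_iR_i^2\le16\Theta/\lambda$. As $M$ is of order $W/\ell$,
\begin{equation}\label{eq:mean}
\min_i\Ex R_i=o(\sqrt\ell).
\end{equation}

\medskip\noindent{\bf Each error is concentrated.}
Let $\bar X,\bar X'$ be maximizers for data $\bar U,\bar U'$. Adding their first-order optimality conditions gives
\[
\frac\mu4\,\Omega(\bar X-\bar X')\le\sum_e(\bar U_e-\bar U'_e)(\bar X_e-\bar X'_e)\le\|\bar U-\bar U'\|_2\sqrt{\Omega(\bar X-\bar X')} .
\]
Hence $R_i$ is a well-defined function of $\bar U$, with Lipschitz constant at most $12/(\mu\sqrt\lambda)$.

We use four standard facts about the logarithmic Sobolev inequality $\mathrm{Ent}(g^2)\le C\,\Ex|\nabla g|^2$ \cite[Ch.~5]{Ledoux}. The uniform law on $[-1,1]$ satisfies it. Changing a density by a factor in $[1/2,2]$ multiplies $C$ by at most an absolute constant. A product measure satisfies it with the largest constant of its factors. Finally, under it an $L$-Lipschitz function deviates from its mean by more than $x$ with probability at most $2\ee^{-x^2/(CL^2)}$.

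Each variable $\xi$, and each product $\chi_e\xi_e$, has density in $[1/4,3/4]$ on $[-1,1]$. For a block $A$ with more than one vertex, consider the vector $(\varepsilon_A(u_e)\xi_{e,A})_{e\in\partial A}$, where $u_e$ is the end of $e$ in $A$. By Lemma~\ref{lem:ml}(ii), its density relative to that of $(\xi_{e,A})_{e\in\partial A}$ lies between
\[
1-N^{-\kappa}\ge\frac12\qquad\text{and}\qquad1+N^{-\kappa}\Big(\frac{1+\theta}{1-\theta}\Big)^{K_0\ell}\le2 .
\]
By independence, the joint law of all the bracketed factors in \eqref{eq:gauge} satisfies a logarithmic Sobolev inequality with an absolute constant. The vector $\bar U$ is a $\sqrt3$-Lipschitz function of these factors. So there is an absolute constant $C_2$ such that every $L$-Lipschitz function $F$ satisfies
\begin{equation}\label{eq:conc}
\Pb\{|F(\bar U)-\Ex F(\bar U)|>C_2L\sqrt\ell\}\le N^{-10}.
\end{equation}
Since $M\le N^3$, we have $|R_i-\Ex R_i|\le C_3\sqrt\ell$ for all $i$, except with probability $N^{-7}$.

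\medskip\noindent{\bf Choosing the edge and rounding.}
The algorithm simulates one independent set of labels on the current graph, with $\sigma\equiv1$. It computes the block estimates and solves \eqref{eq:sdp} for these labels. In the simulation $\tau$ is known, so the algorithm can choose the index $i$ with the smallest simulated $R_i$.

By \eqref{eq:mean} and concentration in both runs, the error on the real data satisfies $R_i\le(3C_3+o(1))\sqrt\ell$, except with probability $O(N^{-7})$. By strong concavity, solving \eqref{eq:sdp} only up to additive error $1$ changes each $R_i$ by $O(1)$. So we may assume $R_i\le4C_3\sqrt\ell$.

The support of $\nu_i$ has $O(\ell)$ blocks. By exhaustive search, find signs $\hat\tau$ on it that minimize $\|X-\hat\tau\hat\tau^\top\|_i$. Let $w_+$ and $w_-$ be the $\nu_i$-masses of the blocks where $\hat\tau$ agrees and disagrees with $\tau$. If $\nu_i\ne0$, then
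\[
4\min\{w_+,w_-\}\le\frac{8w_+w_-}{w_++w_-}=\|\hat\tau\hat\tau^\top-\tau\tau^\top\|_i^2\le4R_i^2\le64C_3^2\ell .
\]

Output the edge $e_i$ and the assignment $y^0_A=\hat\tau_A\hat\sigma_A$, with $\hat\tau_A=1$ off the support of $\nu_i$. Up to a global sign, a block can be wrong for three reasons.
\begin{itemize}
\item Its sign $\hat\tau_A$ is wrong and it lies in the support of $\nu_i$. Such blocks have weight at most $16C_3^2\ell$.
\item It was removed when $\nu_i$ was formed. Such blocks have weight at most $\ell$.
\item It is faulty. Faults are independent and the support of $\nu_{e_i}$ has $O(\ell)$ blocks. So fewer than $\lceil11/\kappa\rceil$ of them are faulty, except with probability $N^{-10}$. Each has weight at most $K_0\ell$.
\end{itemize}
The total is at most $f_2\ell$. \qed

\subsection{Part 3: likelihood improvement}\label{sec:part3}

\begin{proposition}\label{prop:improve}
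Suppose that $\mathcal G$ holds and that all blocks are regular. Given a usable edge $e=uv$ and a rough estimate $y^0$ at it, for any fixed tolerance $f$, one can compute $\sigma_u\sigma_v$ in polynomial time.
\end{proposition}

\begin{proof}
A \emph{candidate} is an assignment obtained from $y^0$ by choosing at most $q$ core blocks $A$ and replacing $y_A^0$ by a member of $L(A)$. A \emph{test set} is a nonempty set of the form $\{w:y_w\ne y'_w\}\cap\cK_j$, where $y,y'$ are candidates and $j\le2q$. There are polynomially many of each. A test set $S$ is sound and meets at most $2q$ blocks, so $|\partial S|\ge\eta\ell$ by \eqref{eq:sound}. Both ends of every edge of $\partial S$ lie in blocks of positive weight.

We \emph{accept} a candidate $y$ if
\begin{equation}\label{eq:accept}
\sum_{e'=ww'\in\partial S}Y_{e'}y_wy_{w'}\ge s|\partial S|\qquad\text{for every test set }S .
\end{equation}
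The output is $y_uy_v$ for any accepted $y$.

Fix the global sign of $\sigma$ as in the definition of a rough estimate, and call a block \emph{wrong} if $y_A^0\ne\sigma_A$. A heavy end of $e$ has weight $2f\ell$, so it is not wrong. Each core block has weight at least $\eta\ell$, so at most $q$ of them are wrong. Hence the assignment $y^\star$ that equals $\sigma$ on the core and $y^0$ elsewhere is a candidate. It satisfies $y^\star_uy^\star_v=\sigma_u\sigma_v$.

\emph{The candidate $y^\star$ is accepted.} Fix a test set $S$. A term of \eqref{eq:accept} equals $\zeta_{e'}$ unless $e'$ joins $S$ to a wrong block $A$ outside the core. There are three kinds of such blocks.
\begin{itemize}
\item Poor blocks. They satisfy $\nu_e(A)\ge|E(A,\cK)|$, so together they send at most $\beta\ell$ edges to the core.
\item Blocks with $\nu_e(A)=(f/\beta)|E(A,\cK)|$. Together they also send at most $\beta\ell$ edges to the core.
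\item The remaining blocks. They have $d_A=\nu_e(A)\le f\ell$ and are not poor. So they are light, and there are at most $q$ of them. They lie outside $\cK_{2q+1}$ and are therefore not linked to any block meeting $S$. They send at most $2q^2\beta\ell$ edges to $S$.
\end{itemize}
At most $4q^2\beta\ell$ terms differ from $\zeta_{e'}$, each by at most $2B$. On $\mathcal G$, the sum is thus at least
\[
2s|\partial S|-8Bq^2\beta\ell=2s|\partial S|-s\eta\ell\ge s|\partial S| .
\]

\emph{Every accepted candidate gives the right answer.} Suppose that $y$ is accepted and $y_uy_v\ne y^\star_uy^\star_v$. The set $T=\{w:y_w\ne y_w^\star\}$ lies in the core and contains $u$ or $v$, so it meets $\cK_0$. It meets at most $2q$ blocks, so it misses $\cK_{j+1}\setminus\cK_j$ for some $j\le2q$. Then $S=T\cap\cK_j$ is a test set.

No block meeting $S$ is linked to a block meeting $T\setminus S$. Hence $|E(S,T\setminus S)|\le q^2\beta\ell$. On all other edges of $\partial S$, the terms of \eqref{eq:accept} for $y$ and $y^\star$ cancel. Adding the two inequalities gives
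\[
2s\eta\ell\le2s|\partial S|\le2Bq^2\beta\ell=s\eta\ell/4,
\]
a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:algo}}\label{sec:end}

The pairs contracted in a round depend only on the current graph and on the simulated labels. The real labels determine only the signs. So the sequence of contracted graphs is independent of $\zeta$.

For each round, consider the data that it would receive if all earlier signs were correct. Given the graph of that round, these data have i.i.d.\ noise $\zeta$, and the preceding bounds apply. If the algorithm fails while $\mathcal G$ holds, then the first incorrect round received exactly these data, and one of its exceptional events occurred. A union bound over the rounds is therefore valid.

A round ending in Step~1 errs with probability at most $\ee^{-DK\ell}\le N^{-10}$. By Propositions~\ref{prop:nonexp}, \ref{prop:exp} and~\ref{prop:improve}, the exceptional events of a round ending in Step~5 have probability $O(N^{-7})$. Each value of $N$ occurs at most once. A round ending in Step~3 errs with probability $O(N^{-D\eta})$ and at least halves $N$. On $\mathcal G$, the final exhaustive search returns the truth. Since $N>\log n$ in every round, the failure probability is at most
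\[
\Pb(\mathcal G^c)+\sum_{N>\log n}O(N^{-7})+\sum_{j\ge0}O\big((2^j\log n)^{-D\eta}\big)=o(1).
\]
There are at most $n$ rounds, and each takes polynomial time. The final search examines at most $2^{\log n}\le n$ assignments. \qed

\section{Proof of Theorem~\ref{thm:erasure}}

We may assume $0<z<1$. Put $t=\log(1/z)$. Suppose that $z>Z$ and that $G_t$ is connected with high probability. Then $t<D$, and $t^\star(G)\le t$ for large $n$. Also $c(G)\to\infty$, because a minimum cut is entirely deleted with probability $z^{c(G)}$. Theorem~\ref{thm:algo} applies.

Conversely, suppose that exact recovery is possible and that $z<Z$. Then $t>D$, and $c(G)\to\infty$ by Theorem~\ref{thm:lower}. If $G_t$ were disconnected with probability bounded away from zero along a subsequence, the same theorem would show that every algorithm fails along it. \qed

\end{document}
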